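\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\Gscr}{\mathcal{G}}
\newcommand{\Dscr}{\mathcal{D}}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\tp}{tp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{conclusion}[theorem]{Conclusion}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{abstract}
A complete theory is {\em pseudofinite} if each of its sentences has a finite model. Every superstable $\aleph_0$-categorical theory is pseudofinite. We show that `superstable' cannot be weakened to `stable' or to `supersimple'. There is a stable $\aleph_0$-categorical Steiner triple system whose theory is not pseudofinite, and there is an $\aleph_0$-categorical supersimple theory of $SU$-rank $1$ which is not pseudofinite. Both come from a Hrushovski construction of a set with no three collinear points in an infinite affine space over $\FF_3$. One sentence true of this set would force any large finite model to violate the Ellenberg--Gijswijt bound.
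\end{abstract}

\title[Stable $\aleph_0$-categorical theories]{Stable $\aleph_0$-Categorical Theories Need Not Be Pseudofinite}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Zilber \cite{Zilber} proved that every sentence of a totally categorical theory has a finite model. Cherlin, Harrington and Lachlan \cite{CHL} extended this to the $\omega$-stable $\aleph_0$-categorical theories, which by \cite{Lachlan} include all the superstable ones. Lachlan had conjectured that they include all the stable ones. Hrushovski refuted this with his stable $\aleph_0$-categorical pseudoplane \cite{Hpseudo}, and later built supersimple analogues \cite{Hsimple}. His examples left open whether the existence of finite models survives outside the superstable case:
\begin{quote}
Is every stable $\aleph_0$-categorical theory pseudofinite? Is every simple, or at least every supersimple, $\aleph_0$-categorical theory pseudofinite?
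\end{quote}
For background on these questions see \cite{Kruckman,Evansmeas}. To our knowledge they have remained open. In this paper we answer them in the negative.

Our approach resembles the construction of strongly minimal Steiner systems by Baldwin and Paolini \cite{BP}, which builds on \cite{Paolini}. They amalgamate inside a class of linear spaces, with a rank that subtracts {\em nullity} from the number of points and a free amalgam that respects lines. The length of a line is then not decided by the rank, and they prescribe it separately. We work with a set $P$ of points in an affine space over $\FF_3$. The rank makes $P$ nearly as large as the whole space, while a separate condition allows only two points of $P$ on each line. The two demands are compatible with amalgamation. By the solution of the cap set problem \cite{CLP,EG}, they are incompatible in large finite spaces.

The rank depends on a real parameter $\alpha$, and each {\em admissible} value (Definition~\ref{control}) gives a complete theory $T_\alpha$. Our results are the following.

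\begin{itemize}
\item {\bf Conclusion~\ref{notpsf}}: Each $T_\alpha$ is $\aleph_0$-categorical and contains a $\forall\exists$-sentence with no finite model.
\item {\bf Theorems~\ref{stable} and \ref{supersimple}}: There are admissible irrational $\alpha$, and for these $T_\alpha$ is stable. The theory $T_{1/21}$ is supersimple of finite rank.
\item {\bf Conclusion~\ref{steiner}}: There is a Steiner triple system whose theory is stable, $\aleph_0$-categorical and not pseudofinite.
\item {\bf Conclusion~\ref{rankone}}: There is an $\aleph_0$-categorical supersimple theory of $SU$-rank $1$ which is not pseudofinite.
\end{itemize}

Earlier results mostly point the other way. Smoothly approximable structures \cite{CH} are pseudofinite, as are the $\aleph_0$-categorical theories with disjoint $n$-amalgamation for all $n$ \cite{Kruckman}. The stable generic graphs for an irrational predimension are pseudofinite \cite{BaldwinShelah}, but they are not $\aleph_0$-categorical. The familiar $\aleph_0$-categorical theories that are not pseudofinite, such as dense linear orders and atomless Boolean algebras, have the strict order property. The closest negative results we know are due to Evans \cite{Evansmeas} and Marimon \cite{Marimon}, who show that certain supersimple $\aleph_0$-categorical Hrushovski constructions are not measurable in the sense of Macpherson and Steinhorn. That does not exclude finite models, since a relation may be much sparser in a finite model than its dimension suggests. Here a first-order sentence gives a lower bound on the exponent of $|P|$, and the cap set theorem gives a smaller upper bound.

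Much of the machinery is borrowed. The control function, and the Baire category argument which makes it unbounded, are from \cite{Hpseudo}; see \cite{Wagnerrel}. The growth condition used for the independence theorem is from \cite{Hsimple}; see \cite{Evanspre}. Counting marked points against an ambient dimension follows Poizat \cite{Poizat}, and $\aleph_0$-categorical supersimple groups are studied in \cite{EvansWagner}. The new step is to combine the bound on lines with Lemmas~\ref{finite} and \ref{translates}. Since our class is not relational, we prove the amalgamation and independence lemmas in full.

Section~\ref{background} isolates the sentence with no large finite model. Section~\ref{rank} introduces the rank. In Section~\ref{class} we build the generic and show that it satisfies the sentence. Section~\ref{indep} proves stability and simplicity, and Section~\ref{further} derives the Steiner system and the example of rank $1$.

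\section{Pseudofiniteness, Linear Spaces and Caps}\label{background}

\subsection{Pseudofinite Theories}

All vocabularies are finite. A complete theory with infinite models is {\em pseudofinite} if each of its sentences has a finite model. It is {\em supersimple} if the type of each finite tuple over each set $C$ does not divide over some finite subset of $C$. We use \cite{Wagnersimple} for the basic properties of dividing and $SU$-rank.

\begin{fact}\label{interp}
Let $N$ be an infinite structure interpretable in $M$ with finitely many parameters. If the theory of $M$ is $\aleph_0$-categorical, stable, supersimple or pseudofinite, then the theory of $N$ has the same property.
\end{fact}

The first three cases are standard. For the last, translate a sentence true in $N$ through the interpretation, add the statement that the interpretation is well defined, and quantify the parameters existentially.

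\subsection{Caps}

A {\em Steiner triple system} is a set with a family of $3$-element subsets, called lines, such that each pair of distinct points lies on exactly one line. A vector space over $\FF_3$ is such a system, the lines being the triples of distinct points with sum $0$. Note that if $x+y+z=0$ and two of $x,y,z$ are equal, then all three are. A {\em cap} is a subset containing no line.

\begin{definition}[Caps in $\tau$]
Let $\tau=\{+,0,P\}$, with $P$ a unary predicate. $\bK^*$ is the class of $\tau$-structures $A$ which are vector spaces over $\FF_3$ and in which $P(A)$ is a cap. We call the points of $P(A)$ {\em marked}. Subspaces always carry the induced marking.
\end{definition}

\begin{fact}[Ellenberg and Gijswijt \cite{EG}]\label{capset}
The largest size of a cap in $\FF_3^n$ is $o(2.756^n)$ as $n\to\infty$.
\end{fact}

\begin{definition}\label{sigma}
Let $\sigma$ be the conjunction of the finitely many universal axioms for $\bK^*$ with the sentence
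$$\forall a_1\ldots a_{20}\,\Big[\,a_1,\ldots,a_{20}\text{ are linearly independent}\ \rightarrow\ \exists x\bigwedge_{i=1}^{20}P(x+a_i)\Big].$$
\end{definition}

Linear independence over $\FF_3$ is quantifier-free, so $\sigma$ is a $\forall\exists$-sentence.

\begin{lemma}\label{finite}
The finite models of $\sigma$ have bounded size.
\end{lemma}

\begin{proof}
Let $A\models\sigma$ have finite dimension $n\geq 20$. The number of linearly independent $20$-tuples in $A$ is
$$\prod_{i=0}^{19}(3^n-3^i)\ \geq\ 3^{20n}\Big(1-\sum_{j\geq1}3^{-j}\Big)\ =\ \tfrac12\,3^{20n}.$$
Each of them has the form $(p_1-x,\ldots,p_{20}-x)$ with $x\in A$ and all $p_i\in P(A)$. So $3^n|P(A)|^{20}\geq\frac12 3^{20n}$. Since $3^{19/20}>2.8$, we get $|P(A)|\geq\frac12(2.8)^n$. By Fact~\ref{capset}, $n$ is bounded.
\end{proof}

\section{The Specific Rank}\label{rank}

Throughout, $\alpha$ is a real number with $0<\alpha\leq 1/21$. In this section a {\em marked space} is any vector space over $\FF_3$ with a subset $P$, not necessarily a cap.

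\begin{definition}\label{delta}
\begin{enumerate}[(1)]
\item For a finite marked space $A$, let
$$\delta(A)=\dim A-\alpha|P(A)|.$$
\item A subspace $A$ of a marked space $N$ is {\em strong} in $N$, written $A\leq N$, if $\delta(Y)>\delta(Y\cap A)$ for every finite subspace $Y\subseteq N$ with $Y\not\subseteq A$.
\end{enumerate}
\end{definition}

If $A$ is spanned by $X=P(A)$, then $\delta(A)=(1-\alpha)|X|-\mathbf{n}(X)$, where $\mathbf{n}(X)=|X|-\dim A$ is the nullity of $X$. So, as in \cite{BP}, we weigh points against nullity. The nullity is now computed in the ambient linear matroid and not line by line.

\begin{lemma}\label{basic}
Let $A,B$ be subspaces of a marked space $N$.
\begin{enumerate}[(1)]
\item If $A,B$ are finite and $A+B$ has exactly $t$ marked points outside $A\cup B$, then
$$\delta(A+B)=\delta(A)+\delta(B)-\delta(A\cap B)-\alpha t.$$
In particular, $\delta$ is submodular.
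\item If $A$ is finite, then $A\leq N$ if and only if $\delta(Y)>\delta(A)$ for all finite subspaces $Y$ with $A\subsetneq Y\subseteq N$.
\item If $A\leq N$, then $A\cap B\leq B$. If $A\leq B\leq N$, then $A\leq N$. Finite intersections and directed unions of strong subspaces are strong.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) is inclusion-exclusion. Item (2) follows from $\delta(Y)-\delta(Y\cap A)\geq\delta(Y+A)-\delta(A)$. For transitivity in (3), if $Y\not\subseteq A$ then $\delta(Y)\geq\delta(Y\cap B)\geq\delta(Y\cap A)$, and at least one inequality is strict. The claims on restriction and unions are immediate from the definition, and the claim on intersections follows from restriction and transitivity.
\end{proof}

\begin{definition}
A marked space $D$ is the {\em free amalgam} $B\oplus_A C$ of its subspaces $B$ and $C$ if $D=B+C$, $B\cap C=A$ and $P(D)=P(B)\cup P(C)$.
\end{definition}

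Any two marked spaces with a common subspace have a free amalgam over it, unique up to isomorphism.

\begin{lemma}\label{free}
Let $D=B\oplus_A C$.
\begin{enumerate}[(1)]
\item Let $Y\subseteq D$ be a finite subspace and let $e$ be the codimension of $(Y\cap B)+(Y\cap C)$ in $Y$. Then
$$\delta(Y)=\delta(Y\cap B)+\delta(Y\cap C)-\delta(Y\cap A)+e.$$
\item If $A\leq C$, then $B\leq D$.
\item If $B,C\in\bK^*$, then $D\in\bK^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) holds because every marked point of $Y$ lies in $B$ or in $C$. For (2), the numbers $\delta(Y\cap C)-\delta(Y\cap A)$ and $e$ are non-negative, and both vanish only if $Y\subseteq B$. For (3), among three marked points on a line, two lie in the same factor. Then the whole line lies in that factor, which is impossible.
\end{proof}

To obtain $\aleph_0$-categoricity we need a lower bound on $\delta$ which tends to infinity, but slowly enough to be preserved by free amalgams.

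\begin{definition}\label{control}
For $n\geq1$ let
$$g_\alpha(n)=\min\Big\{\frac{k-\alpha b}{k}\ :\ k,b\in\mathbb{Z},\ 1\leq k\leq n,\ b\geq0,\ k-\alpha b>0\Big\}.$$
Let $f(n)=\frac12\sum_{i=1}^n g_\alpha(i)$, with $f(0)=0$. We call $\alpha$ {\em admissible} if $f$ is unbounded.
\end{definition}

\begin{lemma}\label{growth}
The function $f$ is strictly increasing, and:
\begin{enumerate}[(1)]
\item $f(n+k)-f(n)\leq k\alpha/2$ for all $n,k\geq 0$;
\item if $1\leq k\leq n$, $b\geq0$ are integers and $k-\alpha b>0$, then $f(n+k)-f(n)\leq k-\alpha b$;
\item $\alpha=1/21$ is admissible, and for this value $f(3n)\leq f(n)+\alpha$;
\item the admissible numbers are comeagre in $(0,1/21)$, so some of them are irrational.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $g_\alpha$ is positive and non-increasing, and $g_\alpha(1)\leq\alpha$. This gives (1). In (2) we have $f(n+k)-f(n)\leq kg_\alpha(n)\leq k-\alpha b$. If $\alpha=1/21$, then $g_\alpha(n)=\alpha/n$, and (3) follows from $\sum_{n<i\leq3n}1/i\leq2$.

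For (4), fix $m$ and a rational $\beta=u/v$ in $(0,1/21)$, with $u,v$ positive integers. Choose $n_0$ with $\sum_{n\leq n_0}1/(2vn)>m$. Suppose
$$\beta<\alpha<\beta+\frac{\beta}{2vn_0}.$$
If $1\leq k\leq n_0$, $b\geq0$ and $k-\alpha b>0$, then $k-\beta b>0$. Hence $k-\beta b\geq1/v$ and $b<n_0/\beta$, and so $k-\alpha b\geq1/(2v)$. Thus $g_\alpha(n)\geq1/(2vn)$ for $n\leq n_0$, and $\sum_n g_\alpha(n)>m$. As $\beta$ was arbitrary, the set of $\alpha$ with $\sum_n g_\alpha(n)>m$ contains a dense open subset of $(0,1/21)$. Intersecting over all integers $m$ proves (4).
\end{proof}

\section{The Class $\bK_\alpha$}\label{class}

From now on $\alpha$ is admissible.

\begin{definition}
$\bK_\alpha$ is the class of finite $A\in\bK^*$ such that $\delta(Y)\geq f(\dim Y)$ for every subspace $Y\subseteq A$. $\hat\bK_\alpha$ is the class of marked spaces all of whose finite subspaces are in $\bK_\alpha$.
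\end{definition}

In each member of $\hat\bK_\alpha$ the point $0$ is unmarked and $\{0\}$ is strong. By Lemma~\ref{growth}(1), all finite spaces without marked points are in $\bK_\alpha$.

\begin{remark}\label{spanned}
It suffices to check $\delta(Y)\geq f(\dim Y)$ when $Y$ is spanned by its marked points. Indeed, if their span has codimension $e$ in $Y$, then passing to $Y$ raises $\delta$ by $e$ and raises $f$ by at most $e\alpha/2$.
\end{remark}

\begin{lemma}\label{amalg}
If $A\leq B\in\bK_\alpha$ and $A\leq C\in\bK_\alpha$, then $D=B\oplus_A C$ is in $\bK_\alpha$, and $B,C\leq D$.
\end{lemma}

\begin{proof}
By Lemma~\ref{free}, only the bound on $\delta$ needs proof. Let $Y\subseteq D$ be spanned by its marked points, so $Y=(Y\cap B)+(Y\cap C)$. By symmetry assume $n=\dim(Y\cap B)\geq\dim(Y\cap C)$. Let $k=\dim(Y\cap C)-\dim(Y\cap A)$. Then $k\leq n$ and $\dim Y=n+k$.

If $k=0$, then $Y\subseteq B$ and we are done. Otherwise $\delta(Y\cap C)-\delta(Y\cap A)$ has the form $k-\alpha b$ with $b\geq0$, and it is positive because $A\leq C$. By Lemmas~\ref{free}(1) and \ref{growth}(2),
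\[\delta(Y)=\delta(Y\cap B)+k-\alpha b\geq f(n)+k-\alpha b\geq f(n+k).\qedhere\]
\end{proof}

\begin{lemma}\label{closure}
Let $N\in\hat\bK_\alpha$ and let $X\subseteq N$ be finite. On the finite subspaces containing $X$, the function $\delta$ attains a minimum $d(X)$. There is a largest subspace $\cl(X)$ at which it is attained. This is the least strong subspace containing $X$, and its dimension is bounded in terms of $|X|$ and $\alpha$ alone.
\end{lemma}

\begin{proof}
The span of $X$ has rank at most $|X|$. Any finite subspace $B$ with $\delta(B)\leq|X|$ has $f(\dim B)\leq|X|$. As $f$ is unbounded, such $B$ have bounded dimension, and $\delta$ takes finitely many values on them. So the minimum exists.

By submodularity the sum of two minimizers is a minimizer, so there is a largest one, $B$. It is strong by Lemma~\ref{basic}(2). If $X\subseteq C\leq N$ and $B\not\subseteq C$, then $\delta(B\cap C)<\delta(B)$, contradicting minimality.
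\end{proof}

\begin{notation}
We write $XY$ for $X\cup Y$, and identify a tuple with its range when convenient. For finite $X,Y$ let $d(X/Y)=d(XY)-d(Y)$. For infinite $C$, let $\cl(C)$ be the union of the $\cl(Y)$, and let $d(X/C)$ be the infimum of the $d(X/Y)$, as $Y$ ranges over the finite subsets of $C$.
\end{notation}

The function $d$ is monotone, $d(X)=d(\cl(X))$, and $d(A)=\delta(A)$ for finite $A\leq N$. Applying submodularity to $\cl(XY)$ and $\cl(Z)$, whose intersection contains $Y$, gives
\begin{equation}\label{mono}
d(X/Z)\leq d(X/Y)\qquad\text{for finite } Y\subseteq Z.
\end{equation}

By Lemmas~\ref{basic} and \ref{amalg}, the usual Fra\"{\i}ss\'e argument for strong embeddings (see \cite{Wagnerrel,BaldwinShi}) gives the following.

\begin{fact}\label{generic}
There is a countably infinite $\Gscr_\alpha\in\hat\bK_\alpha$ such that:
\begin{enumerate}[(1)]
\item if $A\leq\Gscr_\alpha$ is finite and $A\leq B\in\bK_\alpha$, then $B$ embeds over $A$ onto a strong subspace of $\Gscr_\alpha$;
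\item every isomorphism between finite strong subspaces of $\Gscr_\alpha$ extends to an automorphism.
\end{enumerate}
\end{fact}

We call (1) the {\em extension property}, and we write $T_\alpha$ for the theory of $\Gscr_\alpha$.

\begin{lemma}\label{cat}
$T_\alpha$ is $\aleph_0$-categorical. Every $N\models T_\alpha$ is in $\hat\bK_\alpha$ and has the extension property, and every isomorphism between strong subspaces of $N$ is elementary.
\end{lemma}

\begin{proof}
By Fact~\ref{generic}(2), the orbit of an $n$-tuple $a$ of $\Gscr_\alpha$ is determined by the isomorphism type of $(\cl(a),a)$. By Lemma~\ref{closure} there are finitely many of these for each $n$. So $T_\alpha$ is $\aleph_0$-categorical by the Ryll-Nardzewski theorem. In particular, each type of a finite tuple over $\emptyset$ is isolated and realized in $\Gscr_\alpha$.

Membership in $\hat\bK_\alpha$ is expressed by universal sentences. Whether a finite tuple enumerates a strong subspace depends only on its type. Hence the extension property passes to $N$, and isomorphisms between finite strong subspaces of $N$ are elementary. An arbitrary strong subspace is the directed union of the closures of its finite subsets. By Lemma~\ref{basic}(3), an isomorphism between strong subspaces carries these closures to strong subspaces of $N$. So it too is elementary.
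\end{proof}

For finite $X$, the set $\cl(X)$ is finite and invariant over $X$, so $\cl(X)\subseteq\acl(X)$.

The next lemma says that the generic cap is large. For Conclusion~\ref{notpsf} we only need $D(a)\neq\emptyset$. The full statement is used in Conclusion~\ref{rankone}.

\begin{lemma}\label{translates}
Let $a=(a_1,\ldots,a_{20})$ be linearly independent in $\Gscr_\alpha$, and let
$$D(a)=\{x\in\Gscr_\alpha : x+a_i\text{ is marked for all } 1\leq i\leq20\}.$$
Then every $v\in\Gscr_\alpha$ is a sum of $41$ elements of $D(a)$.
\end{lemma}

\begin{proof}
Let $A=\cl(av)$. Form a vector space $B$ by adjoining vectors $x_1,\ldots,x_{40}$, linearly independent over $A$, and put $x_{41}=v-(x_1+\cdots+x_{40})$. Let
$$P(B)=P(A)\cup\{x_j+a_i : 1\leq j\leq41,\ 1\leq i\leq20\}.$$
Write $\bar x_j$ for the image of $x_j$ in $B/A$. Any $40$ of the $\bar x_j$ are linearly independent. By the extension property, it suffices to show that $A\leq B\in\bK_\alpha$.

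We first check that $P(B)$ is a cap. The set $\{0,\bar x_1,\ldots,\bar x_{41}\}$ is a cap in $B/A$. So three marked points forming a line have the same image in $B/A$. That image is not $0$, because $P(A)$ is a cap. If it is $\bar x_j$, then three distinct $a_i$ have sum $0$, contradicting their independence.

Now let $Y\subseteq B$ be a subspace whose image in $B/A$ has dimension $m$. If $m<40$, that image contains at most $m$ of the $\bar x_j$, and so
$$\delta(Y)-\delta(Y\cap A)\geq m-20m\alpha\geq m\alpha.$$
If $m=40$, then
$$\delta(Y)-\delta(Y\cap A)\geq40-820\alpha\geq20\alpha.$$
Both estimates use $\alpha\leq1/21$. In either case $\delta(Y)\geq\delta(Y\cap A)+m\alpha/2$. Hence $A\leq B$, and $\delta(Y)\geq f(\dim Y)$ by Lemma~\ref{growth}(1).
\end{proof}

\begin{conclusion}\label{notpsf}
For every admissible $\alpha$, the $\aleph_0$-categorical theory $T_\alpha$ contains a $\forall\exists$-sentence with no finite model.
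\end{conclusion}

\begin{proof}
By Lemma~\ref{translates}, $\Gscr_\alpha\models\sigma$. Take the conjunction of $\sigma$ with the sentence saying that the number of elements exceeds the bound of Lemma~\ref{finite}.
\end{proof}

\section{Stability and Simplicity}\label{indep}

We work in a large saturated model $N$ of $T_\alpha$. The letters $a,c$ denote finite tuples, and `strong' means strong in $N$ unless another space is named.

\subsection{Irrational Weights}

Here we follow the pattern of \cite{Wagnerrel,BaldwinShi}.

\begin{lemma}\label{base}
Let $\alpha$ be irrational. For every $B\leq N$ and every $a$ there is a countable $A\leq N$ containing $a$ such that $A+B=A\oplus_{A\cap B}B$ and $A+B\leq N$.
\end{lemma}

\begin{proof}
Choose a countable $C\subseteq B$ with $d(a/C)=d(a/B)$, and let $A=\cl(aC)$.

\begin{claim}\label{approx}
Let $\varepsilon>0$. Every finite $X\subseteq A+B$ lies in a finite subspace $E\subseteq A+B$ with $\delta(E)+\alpha t<d(E)+\varepsilon$, where $t$ is the number of marked points of $E$ outside $A\cup B$.
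\end{claim}

To prove the claim, use (\ref{mono}) to choose a finite $C_1\subseteq C$ so large that $d(a/C_1)<d(a/B)+\varepsilon$ and $X\subseteq A_1+B$, where $A_1=\cl(aC_1)$. Let $B_1=A_1\cap B$. Then $B_1$ is strong, $C_1\subseteq B_1$ and $A_1=\cl(aB_1)$. Hence
$$\delta(A_1)-\delta(B_1)=d(a/B_1)<d(a/B)+\varepsilon.$$
Choose a finite strong $B_2$ with $B_1\subseteq B_2\subseteq B$ such that $E=A_1+B_2$ contains $X$. Since $A_1\cap B_2=B_1$, Lemma~\ref{basic}(1) gives
\begin{align*}
\delta(E)+\alpha t&\leq\delta(B_2)+\delta(A_1)-\delta(B_1)\\
&<d(B_2)+d(a/B)+\varepsilon\ \leq\ d(aB_2)+\varepsilon\ \leq\ d(E)+\varepsilon.
\end{align*}
This proves the claim.

Taking $\varepsilon=\alpha$ gives $t=0$, because $d(E)\leq\delta(E)$. So $A+B$ is a free amalgam.

Suppose $A+B$ is not strong. Then there is a finite subspace $Y\not\subseteq A+B$ with $\delta(Y)\leq\delta(X)$, where $X=Y\cap(A+B)$. Since $\alpha$ is irrational and $\dim Y>\dim X$, the number $\varepsilon=\delta(X)-\delta(Y)$ is positive. Take $E$ as in Claim~\ref{approx} for these $X$ and $\varepsilon$. Then $Y\cap E=X$, so $\delta(E+Y)\leq\delta(E)-\varepsilon<d(E)$. This contradicts the definition of $d$.
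\end{proof}

\begin{theorem}\label{stable}
If $\alpha$ is admissible and irrational, then $T_\alpha$ is stable.
\end{theorem}

\begin{proof}
Every set of size $2^{\aleph_0}$ lies in a strong subspace $B$ of that size. For each $a$ choose $A$ as in Lemma~\ref{base}, and record $B_0=A\cap B$ together with the isomorphism type of $(A,a)$ over $B_0$. There are at most $2^{\aleph_0}$ possible records.

Suppose $(A,a)$ and $(A',a')$ have the same record. An isomorphism between them over $B_0$, together with the identity on $B$, induces an isomorphism of the free amalgams $A+B$ and $A'+B$. These are strong, so $\tp(a/B)=\tp(a'/B)$ by Lemma~\ref{cat}. Thus $T_\alpha$ is stable in $2^{\aleph_0}$.
\end{proof}

\subsection{The Rational Weight}

In this subsection $\alpha=1/21$. So all values of $\delta$ are integer multiples of $\alpha$, and all values of $d$ are non-negative integer multiples of $\alpha$.

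For finite $X,Y,Z$, say that $X$ and $Y$ are {\em independent over} $Z$ if $d(X/YZ)=d(X/Z)$. This is symmetric in $X$ and $Y$. It is unchanged if we replace $X,Y,Z$ by $\cl(XZ),\cl(YZ),\cl(Z)$.

\begin{lemma}\label{indbasic}
Let $A\subseteq B$ be finite strong subspaces.
\begin{enumerate}[(1)]
\item If $C\supseteq A$ is finite, strong and independent from $B$ over $A$, then $B+C=B\oplus_A C$ and $\delta(B+C)=d(B+C)$.
\item Every type $\tp(a/A)$ has a realization independent from $B$ over $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) With $t$ as in Lemma~\ref{basic}(1), we have
$$\delta(B)+\delta(C)-\delta(A)=d(B+C)\leq\delta(B+C)=\delta(B)+\delta(C)-\delta(B\cap C)-\alpha t.$$
Since $A$ is strong, this forces $B\cap C=A$, $t=0$ and equality throughout.

(2) By Lemma~\ref{amalg} we can embed $\cl(aA)\oplus_A B$ strongly in $N$ over $B$. The image $a'$ of $a$ realizes $\tp(a/A)$ by Lemma~\ref{cat}. The image of the amalgam is $\cl(a'B)$, so $d(a'/B)=d(a/A)$.
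\end{proof}

\begin{lemma}[Independence Theorem]\label{IT}
Let $A\subseteq E_1\cap E_2$, where $A,E_1,E_2$ are finite strong subspaces and $E_1,E_2$ are independent over $A$. Suppose $\tp(a_1/A)=\tp(a_2/A)$ and $a_i$ is independent from $E_i$ over $A$ for $i=1,2$. Then $\tp(a_1/E_1)\cup\tp(a_2/E_2)$ has a realization independent from $E_1E_2$ over $A$.
\end{lemma}

\begin{proof}
Let $(E_3,a)$ be a copy over $A$ of $(\cl(Aa_1),a_1)$, and hence also of $(\cl(Aa_2),a_2)$. Let $E_{12}=\cl(E_1E_2)$. For $i=1,2$, let $E_{i3}$ be a copy of $\cl(E_ia_i)$ over $E_i$ in which $(\cl(Aa_i),a_i)$ is identified with $(E_3,a)$. By Lemma~\ref{indbasic}(1), the following hold for every pair $\{i,j\}\subseteq\{1,2,3\}$:
\begin{enumerate}[(a)]
\item $A\leq E_i\leq E_{ij}$ and $E_i+E_j=E_i\oplus_A E_j$;
\item $\delta(Y)\geq\delta(E_i+E_j)=\delta(E_{ij})$ whenever $E_i+E_j\subseteq Y\subseteq E_{ij}$.
\end{enumerate}
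Choose linear complements so that $E_i=A\oplus U_i$ and $E_{ij}=A\oplus U_i\oplus U_j\oplus U_{ij}$. Form the vector space
$$E=A\oplus U_1\oplus U_2\oplus U_3\oplus U_{12}\oplus U_{13}\oplus U_{23},$$
and let $P(E)=P(E_{12})\cup P(E_{13})\cup P(E_{23})$. Since $E_{ij}\cap E_{ik}=E_i$, each $E_{ij}$ keeps its marking. Put $S=E_1+E_2$ and $F=E_{13}+E_{23}$. Then $F\cap E_{12}=S$, and by (a) the marked points of $S$ lie in $E_1\cup E_2$. Therefore
\begin{equation}\label{two}
F=E_{13}\oplus_{E_3}E_{23}\qquad\text{and}\qquad E=E_{12}\oplus_S F.
\end{equation}
By Lemma~\ref{free}(3), $P(E)$ is a cap.

\smallskip\noindent
{\bf Step 1.} {\em Each $E_{ij}$ is strong in $E$.}

By symmetry, (\ref{two}) and Lemma~\ref{free}(2), it suffices to show $S\leq F$. Let $S\subsetneq Y\subseteq F$. Put $Z=Y\cap E_3$ and $Y_i=Y\cap E_{i3}$ for $i=1,2$. By Lemma~\ref{free}(1),
\begin{equation}\label{three}
\delta(Y)=\delta(Y_1)+\delta(Y_2)-\delta(Z)+e,
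\end{equation}
where $e$ is the codimension of $Y_1+Y_2$ in $Y$.

\noindent{\bf Case 1.} $Z=A$. We have $\delta(Y_i)\geq\delta(E_i)$, with equality only if $Y_i=E_i$. As $Y\neq S$, one of these inequalities is strict or $e>0$. So (\ref{three}) gives $\delta(Y)>\delta(S)$.

\noindent{\bf Case 2.} $Z\neq A$. Since $E_i\subseteq Y_i$, we have $Y_i\cap(E_i+E_3)=E_i+Z$. By submodularity and (b),
$$\delta(Y_i)-\delta(E_i+Z)\geq\delta(Y_i+E_3)-\delta(E_i+E_3)\geq0.$$
By (a), $\delta(E_i+Z)=\delta(E_i)+\delta(Z)-\delta(A)$. So (\ref{three}) gives $\delta(Y)\geq\delta(S)+\delta(Z)-\delta(A)>\delta(S)$.

\smallskip\noindent
{\bf Step 2.} {\em $E\in\bK_\alpha$.}

By Remark~\ref{spanned}, consider $Y\subseteq E$ spanned by its marked points. Then $Y$ is the sum of the three spaces $Y\cap E_{ij}$. Let $Y'$ be one of them of largest dimension $n$, so that $\dim Y\leq3n$. If $Y=Y'$ there is nothing to prove. Otherwise $\delta(Y)>\delta(Y')$ by Step 1, and by Lemma~\ref{growth}(3),
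$$\delta(Y)\geq\delta(Y')+\alpha\geq f(n)+\alpha\geq f(3n)\geq f(\dim Y).$$

\smallskip
Now embed $E$ strongly in $N$ over $E_{12}$, and identify it with its image. Each $E_{i3}$ is strong, so $a$ realizes $\tp(a_i/E_i)$ by Lemma~\ref{cat}, and $E_{i3}=\cl(E_ia)$. Hence $E=\cl(E_1E_2a)$. By (\ref{two}) and (b),
$$\delta(E)=\delta(F)=\delta(E_1)+\delta(E_2)+\delta(E_3)-2\delta(A)=\delta(E_{12})+\delta(E_3)-\delta(A).$$
That is, $d(a/E_1E_2)=d(a/A)$.
\end{proof}

We finish with the argument of Kim and Pillay \cite{KimPillay}, which here involves only finite sets.

\begin{theorem}\label{supersimple}
Let $\alpha=1/21$. If $C_0\subseteq C$ is finite and $d(a/C)=d(a/C_0)$, then $\tp(a/C)$ does not divide over $C_0$. Consequently $T_{1/21}$ is supersimple, and every $1$-type has $SU$-rank at most $21$.
\end{theorem}

\begin{proof}
We may assume $C$ is finite. Let $A=\cl(C_0)$, $B=\cl(C)$ and $p(x,B)=\tp(a/B)$. A sequence indiscernible over a set is indiscernible over its algebraic closure. So it suffices to show that $p(x,B)$ does not divide over $A$.

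Let $(B_i:i<\omega)$ be $A$-indiscernible with $B_0=B$. By indiscernibility and (\ref{mono}), the numbers $d(B_i/B_0\cdots B_{i-1})$ are non-increasing. So they are constant for $i\geq m$, for some $m\geq1$. Let $A'=\cl(B_0\cdots B_{m-1})$, and let $B'_i=\cl(A'B_i)$ for $i\geq m$. These $B_i$ all have the same type over $A'$. Hence
$$d(B_i/A')=d(B_m/A')=d(B_i/B_0\cdots B_{i-1}),$$
so $B'_i$ is independent from $B'_m\cdots B'_{i-1}$ over $A'$.

By Lemma~\ref{indbasic}(2), choose $a_m$ realizing $p(x,B_m)$ with
$$d(a_m/B'_m)=d(a_m/B_m)=d(a_m/A).$$
Since $A\subseteq A'\subseteq B'_m$, the tuple $a_m$ is independent from $B'_m$ over $A'$. Applying automorphisms over $A'$, we obtain for each $i\geq m$ a realization $a_i$ of $p(x,B_i)\cup\tp(a_m/A')$ which is independent from $B'_i$ over $A'$.

By induction on $k\geq m$, there is a realization of
$$\tp(a_m/A')\cup\bigcup_{m\leq i\leq k}p(x,B_i)$$
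independent from $B'_m\cdots B'_k$ over $A'$. For the inductive step, apply Lemma~\ref{IT} over $A'$, with $E_1=\cl(B'_m\cdots B'_k)$ and $E_2=B'_{k+1}$. By indiscernibility, $\bigcup_{i<\omega}p(x,B_i)$ is consistent. This proves the first assertion.

The values of $d$ are non-negative integer multiples of $\alpha$, so for every $a$ and $C$ there is a finite $C_0\subseteq C$ with $d(a/C)=d(a/C_0)$. Thus $T_{1/21}$ is supersimple. A forking extension lowers $d$ by at least $\alpha$, and a single element has $d\leq1$. This gives the bound on the rank.
\end{proof}

\section{Further Context}\label{further}

In this section we transfer the result to two more restrictive settings, and compare it with what is known. First we remove the predicate $P$, to get an example in the vocabulary of \cite{BP}, which has only a ternary relation for collinearity.

\begin{conclusion}\label{steiner}
There is a Steiner triple system whose theory is stable, $\aleph_0$-categorical and not pseudofinite. The same holds with `supersimple' in place of `stable'.
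\end{conclusion}

\begin{proof}
Let $M=\Gscr_\alpha$, with $\alpha$ admissible and irrational in the first case and $\alpha=1/21$ in the second. Fix two non-isomorphic Steiner triple systems $S_0,S_1$ on the set $\mathbb{Z}/13\mathbb{Z}$; these exist by \cite{ColRosa}. On $S=M\times\mathbb{Z}/13\mathbb{Z}$ take the following lines:
\begin{enumerate}[(i)]
\item on the fibre over $x$, the lines of $S_1$ if $x$ is marked, and those of $S_0$ otherwise;
\item the triples $\{(x,i),(y,j),(z,k)\}$ with $x,y,z$ distinct, $x+y+z=0$ and $i+j+k=0$.
\end{enumerate}
This is a Steiner triple system, and it is interpretable in $M$. By Fact~\ref{interp} and the results above, it remains to interpret $M$ in $S$.

In a Steiner triple system, write $u\circ w$ for the third point on the line through $u$ and $w$, with $u\circ u=u$. This is a quasigroup operation, and the projection $S\to M$ preserves it. Let $W\subseteq S$ be a subsystem with $13$ points. Its image is an affine subspace of $M$, so it has $3^r$ points for some $r$. The fibres of a surjective homomorphism of finite quasigroups have equal size. So $3^r$ divides $13$, and $W$ is a fibre of the projection.

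Thus the fibres are exactly the subsystems with $13$ points, and lying in the same fibre is definable in $S$. On the quotient, $P$ is the set of fibres isomorphic to $S_1$. After naming a point in the fibre over $0$, addition is given by $x+y=0\circ(x\circ y)$.
\end{proof}

\begin{conclusion}\label{rankone}
There is an $\aleph_0$-categorical supersimple theory of $SU$-rank $1$, in a finite relational vocabulary, which is not pseudofinite.
\end{conclusion}

\begin{proof}
Let $\alpha=1/21$, and take $a$ and $D=D(a)$ as in Lemma~\ref{translates}. The sum map $s:D^{41}\to\Gscr_\alpha$ is onto. Let $\Dscr$ be the structure on $D$ whose three relations are the preimages under $s$ of equality, of the graph of addition, and of $P$. Then $\Dscr$ is definable in $\Gscr_\alpha$ over $a$, and it interprets $\Gscr_\alpha$. By Fact~\ref{interp}, its theory is $\aleph_0$-categorical, supersimple and not pseudofinite.

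It remains to show that no formula $\varphi(x,b)$ of this theory, in one free variable and with infinitely many solutions, divides over $\emptyset$. Suppose one does. Then, for some $k$, there are tuples $b_i$ in $D(N)$, for $i<\omega$, such that the sets defined by $\varphi(x,b_i)$ are infinite and $k$-inconsistent. By Ramsey's theorem and compactness, we may take the $b_i$ indiscernible over $a$ in the sense of $T_\alpha$. So $\varphi(x,b_0)$ divides over $a$ in $N$.

Choose a solution $c$ of $\varphi(x,b_0)$ outside the finite set $\cl(ab_0)$. Then $d(c/ab_0)\geq\alpha$. Adjoining $c$ to $\cl(a)$ adds one dimension and at least $20$ marked points, so $d(c/a)\leq1-20\alpha=\alpha$. Hence $d(c/ab_0)=d(c/a)$, contradicting Theorem~\ref{supersimple}.
\end{proof}

\begin{remark}
We compare these examples with the positive results.
\begin{enumerate}[(i)]
\item Stability and supersimplicity cannot be achieved together. A theory with both properties is superstable, and if it is $\aleph_0$-categorical then it is pseudofinite by \cite{Lachlan,CHL}. So $T_\alpha$ is strictly stable for irrational $\alpha$, and $T_{1/21}$ is unstable.
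\item The inequality $\delta\geq f$ does not forbid marked lines. A two-dimensional space whose marked points form a line missing $0$ has rank $2-3\alpha$, far above $f(2)$. As with line length in \cite{BP}, the restriction is imposed separately. It is maintained by Lemma~\ref{free}(3).
\item We find one sentence with no finite model, and make no claim of finite axiomatizability. Our argument does not decide whether a finitely axiomatizable $\aleph_0$-categorical theory must have the strict order property (see \cite{Macpherson}).
\end{enumerate}
\end{remark}

The obstruction in Lemma~\ref{finite} uses the group. So it does not apply to Hrushovski's original pseudoplanes, and the following remains.

\begin{question}
Is there a stable $\aleph_0$-categorical theory which is not pseudofinite and interprets no infinite group?
\end{question}

\begin{thebibliography}{CHL85}

\bibitem[BP21]{BP} J.~T. Baldwin and G.~Paolini, {\em Strongly minimal Steiner systems I: existence}, J. Symb. Log. 86 (2021), 1486--1507.

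\bibitem[BS97]{BaldwinShelah} J.~T. Baldwin and S.~Shelah, {\em Randomness and semigenericity}, Trans. Amer. Math. Soc. 349 (1997), 1359--1376.

\bibitem[BS96]{BaldwinShi} J.~T. Baldwin and N.~Shi, {\em Stable generic structures}, Ann. Pure Appl. Logic 79 (1996), 1--35.

\bibitem[CHL85]{CHL} G.~Cherlin, L.~Harrington and A.~H. Lachlan, {\em $\aleph_0$-categorical, $\aleph_0$-stable structures}, Ann. Pure Appl. Logic 28 (1985), 103--135.

\bibitem[CH03]{CH} G.~Cherlin and E.~Hrushovski, {\em Finite Structures with Few Types}, Princeton University Press, 2003.

\bibitem[CR99]{ColRosa} C.~J. Colbourn and A.~Rosa, {\em Triple Systems}, Oxford University Press, 1999.

\bibitem[CLP17]{CLP} E.~Croot, V.~F. Lev and P.~P. Pach, {\em Progression-free sets in $\mathbb{Z}_4^n$ are exponentially small}, Ann. of Math. 185 (2017), 331--337.

\bibitem[EG17]{EG} J.~S. Ellenberg and D.~Gijswijt, {\em On large subsets of $\FF_q^n$ with no three-term arithmetic progression}, Ann. of Math. 185 (2017), 339--343.

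\bibitem[Eva02]{Evanspre} D.~M. Evans, {\em $\aleph_0$-categorical structures with a predimension}, Ann. Pure Appl. Logic 116 (2002), 157--186.

\bibitem[Eva23]{Evansmeas} D.~M. Evans, {\em Higher amalgamation properties in measured structures}, Model Theory 2 (2023).

\bibitem[EW00]{EvansWagner} D.~M. Evans and F.~O. Wagner, {\em Supersimple $\omega$-categorical groups and theories}, J. Symb. Log. 65 (2000), 767--776.

\bibitem[Hru88]{Hpseudo} E.~Hrushovski, {\em A stable $\aleph_0$-categorical pseudoplane}, unpublished notes, 1988.

\bibitem[Hru97]{Hsimple} E.~Hrushovski, {\em Simplicity and the Lascar group}, unpublished notes, 1997.

\bibitem[KP97]{KimPillay} B.~Kim and A.~Pillay, {\em Simple theories}, Ann. Pure Appl. Logic 88 (1997), 149--164.

\bibitem[Kru19]{Kruckman} A.~Kruckman, {\em Disjoint $n$-amalgamation and pseudofinite countably categorical theories}, Notre Dame J. Form. Log. 60 (2019), 139--160.

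\bibitem[Lac74]{Lachlan} A.~H. Lachlan, {\em Two conjectures regarding the stability of $\omega$-categorical theories}, Fund. Math. 81 (1974), 133--145.

\bibitem[Mac91]{Macpherson} H.~D. Macpherson, {\em Finite axiomatizability and theories with trivial algebraic closure}, Notre Dame J. Form. Log. 32 (1991), 188--192.

\bibitem[Mar22]{Marimon} P.~Marimon, {\em On the non-measurability of $\omega$-categorical Hrushovski constructions}, arXiv preprint, 2022.

\bibitem[Pao20]{Paolini} G.~Paolini, {\em New $\omega$-stable planes}, Rep. Math. Logic 55 (2020).

\bibitem[Poi99]{Poizat} B.~Poizat, {\em Le carr\'e de l'\'egalit\'e}, J. Symb. Log. 64 (1999), 1339--1355.

\bibitem[Wag94]{Wagnerrel} F.~O. Wagner, {\em Relational structures and dimensions}, in: Automorphisms of First-Order Structures, Oxford University Press, 1994, 153--180.

\bibitem[Wag00]{Wagnersimple} F.~O. Wagner, {\em Simple Theories}, Kluwer, 2000.

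\bibitem[Zil93]{Zilber} B.~Zilber, {\em Uncountably Categorical Theories}, American Mathematical Society, 1993.

\end{thebibliography}

\end{document}
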